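# Intrinsic knotting: a finite-type characterization and undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that intrinsic knotting of graphs is detected by Vassiliev invariants of bounded order. We then prove that no algorithm decides, given a graph and a list of its cycles, whether every embedding knots one of the listed cycles. This holds in every 3-manifold. Finally, from any integer polynomial we construct a graph that has a knotted Hamiltonian cycle in every embedding in $S^3$ if and only if the polynomial has no rational zero.

## 1. Introduction

Graphs are finite and, unless stated otherwise, simple. Everything is piecewise linear, and embeddings are in $S^3$ unless another manifold is named. Cycles carry fixed orientations, and $|C|$ is the number of edges of a cycle $C$. Vassiliev invariants take values in arbitrary abelian groups. We write $a_2$ for the coefficient of $z^2$ in the Conway polynomial.

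### Previous results

A graph is *intrinsically knotted* if every embedding of it contains a knotted cycle. Conway and Gordon [CG] gave the first example by showing that every embedding of $K_7$ has a knotted Hamiltonian cycle. Flapan, Howards, Lawrence and Mellor [FHLM] showed that intrinsic knotting and intrinsic linking do not depend on the ambient 3-manifold. The central problem is to recognize when knotting is forced.

For linking, this problem is solved. By Robertson, Seymour and Thomas [RST], a graph is intrinsically linked if and only if every embedding contains two cycles with odd linking number.

For knotting, the set of minor-minimal examples is finite [RS] but unknown; the latest list has 3028 candidates [MP]. The known algebraic criteria, due to Foisy [Fo], Taniyama and Yasuhara [TY], and Miller and Naimi [MN], use $a_2$. They are sufficient conditions, and their necessity is open [MN, Na, MP]. To my knowledge, it was not known that Vassiliev invariants of any order detect intrinsic knotting. The lists of knots that can occur as the cycles of one embedding have been determined for particular graphs, such as theta-graphs [Ki], $K_4$ [Ya], and $K_5$ and $K_{3,3}$ [TY].

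The standard decision problems about objects in $S^3$ are solvable. Examples are unknot recognition [Hk], equivalence of spatial graphs [FMQR], and embeddability of 2-complexes [MSTW]. The lower bounds I know of are complexity-theoretic, such as the NP-hardness results of [dMRST]. Undecidability is known for knots in dimension five and higher [NW].

### New results

**Theorem A.** *Let $f$ be an embedding of a graph $G$. For each cycle $C$, let $J_C$ be a knot with the same Vassiliev invariants as $f(C)$ up to order $|C|-2$. Then $G$ has an embedding in which every cycle $C$ has knot type $J_C$. Consequently:*

1. *A graph with $n$ vertices is intrinsically knotted if and only if every embedding has a cycle that is distinguished from the unknot by a Vassiliev invariant of order at most $n-2$.*
2. *There is an absolute constant $N$ such that (1) holds for all graphs with $N$ in place of $n-2$.*
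3. *A graph has a non-slice cycle in every embedding if and only if it has a cycle of Arf invariant $1$ in every embedding.*

**Theorem B.** *From an integer polynomial $P$ one can compute a graph and a set $\mathcal F$ of its cycles with the following property. For every 3-manifold $M$, the graph has an embedding in $M$ in which each cycle of $\mathcal F$ bounds a disc if and only if $P$ has an integer zero.*

*Hence no algorithm decides whether a given graph can be embedded in $M$ with given cycles unknotted.*

In particular, when such an embedding in $S^3$ exists, there is no computable bound on the number of crossings it needs. Otherwise one could enumerate diagrams and apply Haken's algorithm.

The third theorem needs no list of cycles. It concerns exactly the property that Conway and Gordon proved for $K_7$.

**Theorem C.** *From an integer polynomial $P$ one can compute a graph $G^*$ such that every embedding of $G^*$ in $S^3$ has a knotted Hamiltonian cycle if and only if $P$ has no rational zero.*

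A recent preprint [OA] (see also [Su]) proves that the existence of rational zeros is undecidable. Granting that result, which I have not checked, **the Conway–Gordon property of a graph is undecidable**. Theorems A, B and C themselves do not depend on it.

Ordinary intrinsic knotting is decidable, non-constructively, by graph minor theory. I do not obtain an explicit algorithm for it or a value of $N$, and the question whether $N=2$ [MN, Question 3] remains open. Theorem B shows that no algorithm for ordinary intrinsic knotting can extend to arbitrary lists of cycles.

**Sources of the methods.** Taniyama and Yasuhara [TY] used low-order local moves to realize knots in particular graphs. Lemma 3 below is a form of the $D_4$ lemma of [TY, Fo]. Section 7 uses the exclusive-or gadget of Garey, Johnson and Tarjan [GJT], Shamir's secret sharing [Sh], and the idea of verifying a statement through private, pairwise consistent local views [BGW, IKOS].

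## 2. Quoted results

A *simple $C_k$-tree* for a knot is a thin thickening of an embedded unitrivalent tree with $k+1$ ends. Each end is a small disc pierced once by the knot, and the tree is otherwise disjoint from the knot. *Surgery* on the tree replaces the $k+1$ strands in a regular neighbourhood of it by new strands with the same endpoints [Ha].

**(Q1)** After any one strand is deleted, the old and new tangles are isotopic relative to the boundary of this neighbourhood [Ha, §3].

**(Q2)** Two knots are related by isotopies and surgeries on simple $C_k$-trees if and only if their Vassiliev invariants of order less than $k$ agree (Goussarov [Go]; Habiro [Ha, Theorems 1.1 and 3.17]). For $k=2$ this holds for any two knots. For $k=3$ it holds exactly when their values of $a_2$ agree.

**(Q3)** For a knot diagram with a base point, $a_2=\sum\operatorname{sign}(c)\operatorname{sign}(d)$. The sum is over ordered pairs of crossings met in the order: over at $c$, under at $d$, under at $c$, over at $d$ [PV].

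**(Q4)** For every embedding of $K_6$,
$$2\sum_{|C|=6}a_2(C)-2\sum_{|C|=5}a_2(C)=\sum_{\{T,T'\}}\operatorname{lk}(T,T')^2-1,$$
where the last sum is over pairs of disjoint triangles [Ni, Theorem 1.3]. Thus some pair has nonzero linking number. If all cycles are unknotted, some pair has linking number $\pm1$.

**(Q5)** For $n\ge2$, ribbon knots form a subgroup of index two in the group of knots modulo Vassiliev invariants of order at most $n$ [Ng, Theorem 4.1]. Slice knots have Arf invariant $0$, so this subgroup is the kernel of the Arf invariant.

**(Q6)** Every compact polyhedron in a simply connected 3-manifold embeds in $S^3$. This is [FHLM, Proposition 2] together with Perelman's proof of the Poincaré conjecture.

**(Q7)** No algorithm decides whether an integer polynomial has an integer zero (Davis, Putnam, Robinson and Matiyasevich; see [Ma]).

## 3. Changing one cycle at a time

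**Lemma 1.** *Let $f$ be an embedding of $G$, let $k\geq 1$, and let $E$ be a set of at most $k+1$ edges of a cycle $C$. Let $J$ be a knot whose Vassiliev invariants of order less than $k$ agree with those of $f(C)$. Then there is an embedding $g$ such that:*

- *$g(C)$ has knot type $J$;*
- *$g|_H$ is ambient isotopic to $f|_H$ for every subgraph $H$ that omits an edge of $E$.*

*Proof.* By (Q2) and induction, we may assume that $J$ is obtained from $f(C)$ by surgery on one simple $C_k$-tree. At this stage the tree may meet the rest of $f(G)$.

An ambient isotopy preserving $f(C)$ as a set can carry any $k+1$ points of $f(C)$ to any other $k+1$ points in the same cyclic order. Apply such an isotopy to the tree, leaving $f$ unchanged. We may thus assume that all ends of the tree lie in interiors of edges, with at least one on each edge of $E$.

The core of the tree and $f(G)$ are both one-dimensional. After a small isotopy fixing $f(C)$, and after thinning, the tree is therefore disjoint from $f(G)\setminus f(C)$. These operations do not change the knot type produced by surgery.

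Now perform the surgery on $f(G)$ to obtain $g$. A subgraph omitting an edge of $E$ omits one of the strands, so (Q1) applies to it. ∎

**Proof of Theorem A.** Apply Lemma 1 to each cycle $C$ in turn, with $E$ the set of all its edges and $k=|C|-1$. No other cycle contains $E$, so each step changes only the knot type of $C$. This proves the main assertion.

For (1), suppose that in some embedding no cycle is distinguished from the unknot in order at most $n-2$. Taking every $J_C$ to be the unknot gives a knotless embedding. The converse is immediate.

For (2), there are finitely many minor-minimal intrinsically knotted graphs [RS]. Let $N+2$ bound their numbers of vertices. An intrinsically knotted graph $G$ has one of them, $H$, as a minor. By deleting and contracting edges in space, any embedding of $G$ induces an embedding of $H$ whose knots all occur in the embedding of $G$. Apply (1) to $H$.

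For (3), suppose that all cycles of some embedding have Arf invariant $0$. By (Q5) we can take every $J_C$ to be slice. The converse holds because slice knots have Arf invariant $0$. ∎

## 4. Encoding equations in a family of sets

Fix a finite system $\Sigma$ of polynomial equations with integer coefficients. All constructions from now on are computable from $\Sigma$. Let $R$ denote $\mathbb Z$ or $\mathbb Q$.

### 4.1 Bilinear systems

A *bilinear system* is a simple bipartite graph, with left and right vertices, whose edges are partitioned into *classes*. Each class is designated an *equality class* or a *path class*, and the edges of a path class form a path. A *solution* assigns a number $x_v$ to each vertex so that:

- in an equality class, the products $x_ux_v$ over its edges $uv$ are all equal;
- in a path class, the alternating sum of these products along the path is zero.

Multiplying all left values by one constant and all right values by another preserves solutions.

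**Lemma 2.** *There is a bilinear system $B$, with a left vertex $\alpha$ and a right vertex $\beta$, such that $\Sigma$ is solvable over $R$ if and only if $B$ has a solution over $R$ with $x_\alpha=x_\beta=1$. The same $B$ works for both rings, and $\alpha\beta$ is an edge in an equality class.*

*Proof.* By naming intermediate results, rewrite $\Sigma$ using $z_0=0$, $z_1=1$, and equations of the forms $z_iz_j=z_k$ and $z_i+z_j=z_k$. Each vertex of $B$ will have a *type*, which is the index of an unknown. Using new vertices each time, create the following classes:

- For $z_0=0$, a path class with one edge, whose ends have types $0,1$.
- For $z_iz_j=z_k$, an equality class with two disjoint edges, whose ends have types $i,j$ and $k,1$.
- For $z_i+z_j=z_k$, a path class with five edges, whose successive vertices have types $1,i,0,k,1,j$.

Add vertices $\alpha$ and $\beta$ of type $1$. Join $\alpha$ to every right vertex and $\beta$ to every left vertex. For each type $k$, make one equality class from the edges $\alpha v$ and $u\beta$ with $v$ or $u$, respectively, of type $k$.

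When $x_\alpha=x_\beta=1$, these last classes say exactly that all vertices of type $k$ have a common value $z_k$, with $z_1=1$. The earlier classes then say
$$z_0=0,\qquad z_iz_j=z_k,\qquad z_i-0+0-z_k+z_j=0. \qquad ∎$$

### 4.2 The family $F$

Introduce two symbols $v^-,v^+$ for each vertex $v$ of $B$, and one symbol $\ell$ for each class $\ell$. Number the symbols $1,\dots,m$ in five consecutive groups:
$$\{u^-:u\text{ left}\},\quad\{v^-:v\text{ right}\},\quad\{u^+:u\text{ left}\},\quad\{v^+:v\text{ right}\},\quad\{\text{classes}\}.$$
We identify a set $S\subseteq[m]=\{1,\dots,m\}$ with its indicator vector $(s_1,\dots,s_m)$.

For an edge $e=uv$ of class $\ell$, put $I_e=\{u^-,v^-,u^+,v^+\}$, and define its *cube* by
$$D_e=\{\{\ell\}\cup U:U\subseteq I_e\}.$$
Let $D$ be the union of all the cubes. For a function $\varphi$ on $D$, put
$$\Delta_e\varphi=\sum_{U\subseteq I_e}(-1)^{|U|}\varphi(\{\ell\}\cup U).$$
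Obtain $F$ from $D$ by removing:

- the set $\{\ell\}$, for each equality class $\ell$;
- the set $\{\ell,v^-,v^+\}$, for each path class $\ell$ and each interior vertex $v$ of its path.

The family $F$ has two properties that we need.

**(F1)** *An $R$-valued assignment $x$ solves $B$ if and only if there is a function $\varphi:D\to R$ that vanishes on $F$ and satisfies $\Delta_{uv}\varphi=x_ux_v$ for every edge $uv$.*

To see this, let $\varphi$ vanish on $F$. On an equality class $\ell$ we have $\Delta_e\varphi=\varphi(\{\ell\})$, which is an arbitrary common value. On a path class we have $\Delta_{uv}\varphi=t_u+t_v$, where $t_v=\varphi(\{\ell,v^-,v^+\})$ is arbitrary at interior vertices and zero at both ends. A sequence has this form exactly when its alternating sum is zero. Different classes involve disjoint parts of $D$, so (F1) follows.

For $S=\{\ell\}\cup U\in D$, define its *key* by
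$$\kappa(S)=\begin{cases}S&\text{if }|U|\le2,\\ U&\text{if }|U|\ge3.\end{cases}$$

**(F2)** *If $S,S'\in D$ and $\kappa(S)\subseteq S'$, then $S\subseteq S'$.*

This is immediate when $|U|\le2$. When $|U|\ge3$, the set $U$ involves both ends of its edge. It therefore determines that edge and its class, so any member of $D$ containing $U$ also contains $\ell$.

## 5. Necklaces

### 5.1 A fourth difference of $a_2$

Fix a generic diagram of an embedded graph. For oriented edges $e,e'$, let $\omega(e,e')$ be the sum of the signs of the crossings at which $e$ passes over $e'$. Extend $\omega$ bilinearly to rational 1-chains. On disjoint oriented cycles, $\omega$ is the linking number.

Suppose that a cycle is a concatenation of paths $Q_1\cdots Q_r$. Put the base point at the start of $Q_1$. Group the terms of (Q3) according to which paths contain their four passages. This gives
$$a_2(Q_1\cdots Q_r)=\sum_{i<j<k<l}\omega(Q_i,Q_k)\,\omega(Q_l,Q_j)+\sum_{|I|\le3}\theta_I,\tag{1}$$
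where $\theta_I$ depends only on the paths $Q_i$ with $i\in I$.

**Lemma 3.** *Let $Q_i^0,Q_i^1$ be rational 1-chains for $i\in[m]$, and put $\Lambda_i=Q_i^1-Q_i^0$. Suppose that*
$$\psi(S)=\sum_{i<j<k<l}\omega(Q_i^{s_i},Q_k^{s_k})\,\omega(Q_l^{s_l},Q_j^{s_j})+\theta(S),\tag{2}$$
*where $\theta$ is a sum of functions that each depend on at most three coordinates of $S$. Set*
$$x_u=\omega(\Lambda_{u^-},\Lambda_{u^+})\ \ (u\text{ left}),\qquad x_v=\omega(\Lambda_{v^+},\Lambda_{v^-})\ \ (v\text{ right}).$$
*Then $\Delta_{uv}\psi=x_ux_v$ for every edge $uv$. In particular, if $\psi$ vanishes on $F$, then $x$ solves $B$.*

*Proof.* The operator $\Delta_{uv}$ kills every term that is independent of one of the coordinates $u^-<v^-<u^+<v^+$. Only the term with these four indices survives, and by bilinearity its alternating sum is $x_ux_v$. The last assertion follows from (F1). ∎

### 5.2 Realizing a solution

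The *necklace* $\mathcal N$ consists of $m$ disjoint triangles, called *beads*, joined in cyclic order. Each bead has an entry vertex and an exit vertex. Its *0-route* is the edge between them, and its *1-route* is the path through the third vertex. A path of five edges, the $i$th *connector*, runs from the exit of bead $i$ to the entry of bead $i+1$, with indices modulo $m$. Its middle edge is called $h_i$.

Orient bead $i$ as the cycle $L_i=(\text{1-route})-(\text{0-route})$. For $S\subseteq[m]$, let $C_S$ be the cycle that takes route $s_i$ through bead $i$ for every $i$. The four beads indexed by $I_{\alpha\beta}$ are called *special*.

By (1) and Lemma 3, every embedding of $\mathcal N$ satisfies
$$\Delta_{uv}\big(S\mapsto a_2(C_S)\big)=\operatorname{lk}(L_{u^-},L_{u^+})\,\operatorname{lk}(L_{v^-},L_{v^+}).\tag{3}$$

**Proposition 4.** *Let $x$ be an integer solution of $B$ with $x_\alpha,x_\beta\in\{0,1,-1\}$. Then $\mathcal N$ has an embedding such that:*

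1. *$C_S$ is unknotted for every $S\in F$;*
2. *the special beads form the split union of $L_{\alpha^-}\cup L_{\alpha^+}$ and $L_{\beta^-}\cup L_{\beta^+}$, and these are trivial or Hopf links with linking numbers $x_\alpha$ and $x_\beta$.*

*Proof.* Choose $\varphi:D\to\mathbb Z$ as in (F1). Call $S\in D$ *correct* if $a_2(C_S)=\varphi(S)$ and, when $S\in F$, the cycle $C_S$ is unknotted.

*Step 1: the special beads.* Draw $\mathcal N$ in the plane, with the 0-routes of $\alpha^\pm$ on the inside of the necklace and those of $\beta^\pm$ on the outside. Push a finger from the 0-route of $\alpha^-$ across the inner face, so that it crosses the 0-route of $\alpha^+$ twice. Do the same for $\beta^\pm$ across the outer face. Choose the four crossings so that condition 2 holds.

If $S$ meets $I_{\alpha\beta}$, the diagram of $C_S$ has at most two crossings, so $C_S$ is unknotted. Since $\alpha\beta$ lies in an equality class, these are exactly the fifteen members of $D_{\alpha\beta}$ that belong to $F$. The sixteenth is correct by (3), because $\Delta_{\alpha\beta}\varphi=x_\alpha x_\beta$.

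*Step 2: the other linking numbers.* For each $v\ne\alpha,\beta$, make crossing changes between the 1-routes of $v^-$ and $v^+$ until
$$\operatorname{lk}(L_{v^-},L_{v^+})=x_v.\tag{4}$$
This does not affect the special beads, the other pairs of beads, or the cycles indexed by $D_{\alpha\beta}$. Now (4) holds for all $v$.

*Step 3: the remaining cycles.* Treat the sets $S\in D\setminus D_{\alpha\beta}$ in order of increasing size. For each, let $E$ consist of one edge from the 1-route of every bead in $\kappa(S)$. We first check that applying Lemma 1 to $C_S$ and $E$ preserves all earlier work.

- If $S'\in D$ and $C_{S'}$ contains $E$, then $S\subseteq S'$ by (F2). Such an $S'$ has not been treated earlier and does not lie in $D_{\alpha\beta}$.
- The key $\kappa(S)$ contains a class symbol or has at least three elements. It is therefore contained in no pair $\{v^-,v^+\}$, so (4) is preserved.
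- If $\kappa(S)\subseteq I_{\alpha\beta}$, then (F2) gives $S\in D_{\alpha\beta}$, which is false. So condition 2 is preserved.

If $|\kappa(S)|\le3$, Lemma 1 with $k=2$ lets us give $C_S$ any knot type. Choose the unknot if $\varphi(S)=0$. Otherwise choose a connected sum of trefoils or of figure-eight knots with $a_2=\varphi(S)$.

If $|\kappa(S)|=4$, then $S$ is the largest member of a cube $D_{uv}$, and $S\in F$. The other fifteen members of this cube are already correct. By (3) and (4), the alternating sum of $a_2$ over the cube is $x_ux_v=\Delta_{uv}\varphi$. Hence $a_2(C_S)=\varphi(S)=0$, and Lemma 1 with $k=3$ lets us unknot $C_S$.

At the end, every member of $D$ is correct. ∎

## 6. Proof of Theorem B

A necklace is planar, and its planar embedding corresponds to the zero solution of $B$. We exclude that solution using the intrinsic linking of $K_6$.

Take two disjoint copies $X,Y$ of $K_6$. In each of their triangles, fix one edge as its 0-route. A *mode* $\mu$ consists of an ordered pair of disjoint oriented triangles in $X$ and another such pair in $Y$.

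For each mode take a copy $\mathcal N_\mu$ of $\mathcal N$. Identify its beads $\alpha^-,\alpha^+$ with the chosen triangles of $X$, and its beads $\beta^-,\beta^+$ with those of $Y$, respecting orientations and 0-routes. For each $i$, also identify the directed edges $h_i$ of all the copies; this will be used in Section 7.

Call the resulting simple graph $G$. Write $C_{\mu,S}$ for the cycle $C_S$ of $\mathcal N_\mu$. Let $\mathcal F_0$ consist of all cycles of $X$ and $Y$, together with all $C_{\mu,S}$ for $S\in F$.

**Proposition 5.** *The graph $G$ has an embedding in which all cycles of $\mathcal F_0$ are unknotted if and only if $\Sigma$ has an integer solution.*

*Proof.* Suppose that such an embedding is given. By (Q4), there is a mode $\mu$ whose two pairs of triangles both have linking number $1$. The function $S\mapsto a_2(C_{\mu,S})$ vanishes on $F$. By (3) and (F1), the linking numbers of the pairs of beads in $\mathcal N_\mu$ form an integer solution of $B$ with $x_\alpha=x_\beta=1$. Apply Lemma 2.

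For the converse we need a suitable embedding of $K_6$. Draw a triangular prism in the plane, with one triangle inside the other, and add both diagonals of each quadrilateral face. This is a diagram of $K_6$ with three crossings. The only cycle containing all three crossings is the hexagon formed by the diagonals. Choose the crossings to unknot it. Then every cycle is unknotted. Each pair of disjoint triangles has zero or two crossings, so it is a trivial or Hopf link.

Embed $X$ and $Y$ in this way in disjoint balls, and embed the edges $h_i$ as disjoint arcs elsewhere. Let $x$ be an integer solution of $B$ with $x_\alpha=x_\beta=1$.

For a mode $\mu$ with linking numbers $\lambda,\lambda'\in\{0,\pm1\}$, multiply the left values of $x$ by $\lambda$ and the right values by $\lambda'$. Apply Proposition 4 to this solution. In the resulting embedding of $\mathcal N_\mu$, the special beads form the same ordered oriented link as the four triangles of $\mu$. Move them onto those triangles by an ambient isotopy. A further isotopy in the complement of this link puts the disjoint arcs $h_i$ in their prescribed positions.

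Do this for every mode. Then put the unshared parts of the necklaces in general position, by isotopies of the individual necklaces that fix their shared parts. The union is the required embedding of $G$. ∎

**Proof of Theorem B.** Take $\Sigma$ to be the equation $P=0$. Form $G^+$ by joining a new vertex $o$ to every vertex of $G$. Let $\mathcal F$ consist of $\mathcal F_0$ and all triangles through $o$.

If $P$ has an integer zero, extend the embedding from Proposition 5 arbitrarily to $G^+$. By Theorem A, we can unknot the triangles through $o$ without changing any other knot type. The graph and discs bounded by the cycles of $\mathcal F$ lie in a ball, which embeds in $M$.

Conversely, suppose that $G^+$ is embedded in $M$ and every cycle of $\mathcal F$ bounds a disc. We argue as in [FHLM]. The triangles through $o$ generate $\pi_1(G^+,o)$, so the embedding lifts to the universal cover of $M$. The discs lift as well. By (Q6), the union of the lifted graph and discs embeds in $S^3$. Proposition 5 now gives an integer zero of $P$.

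Undecidability follows from (Q7). ∎

## 7. Hamiltonian cycles

We will enlarge $G$ so that its Hamiltonian cycles represent exactly the cycles $C_{\mu,S}$ with $S\in F$. The difficulty is that an arbitrary embedding may tangle the added edges, and this could cancel the equations carried by $a_2$. We prevent this by testing membership in $F$ in such a way that any four pieces of the test reveal nothing about $S$.

### 7.1 Registers

Let $G'$ be a graph, possibly with isolated vertices, with disjoint directed edges $h_1,\dots,h_m$, where $m\ge3$. A *register* $\rho$ is a finite nonempty set of states, together with a nonempty set $W_\rho(\sigma)\subseteq V(G')$ for each state $\sigma$. We say that $\sigma$ *collects* these vertices. Suppose that a nonempty finite sequence of registers is assigned to each $h_i$.

A *configuration* consists of a cycle $C$ of $G'$ containing every $h_i$, and a state $\sigma_\rho$ for each register, such that $V(C)$ and the sets $W_\rho(\sigma_\rho)$ partition $V(G')$.

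**Lemma 6.** *One can construct a simple graph $G^*$ containing $G'-\{h_1,\dots,h_m\}$, and a directed path $Z_\rho(\sigma)$ in $G^*$ for each register and state, with the following properties.*

1. *The Hamiltonian cycles of $G^*$ are exactly the cycles obtained from configurations by replacing each $h_i$ with the concatenation of the paths $Z_\rho(\sigma_\rho)$ of its registers.*
2. *For every embedding $f$ of $G'$, there is an embedding of $G^*$ in which each Hamiltonian cycle has the knot type of $f(C)$, where $C$ is the cycle of its configuration.*

*Proof.* We first construct a multigraph with constraints, and then enforce the constraints.

*The multigraph.* Subdivide each $h_i$ into consecutive paths, one for each of its registers. In the path for $\rho$, mark one edge as the *selector*, and mark one edge for each pair $(\sigma,w)$ with $w\in W_\rho(\sigma)$. Leave at least two unmarked edges before and after each marked edge.

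Replace the selector by parallel edges $e_\sigma$, one for each state. For the edge $rr'$ marked by $(\sigma,w)$, add edges $rw$ and $wr'$. Require that exactly one edge be used from each of the pairs
$$\{rr',e_\sigma\},\qquad\{rr',rw\},\qquad\{rr',wr'\}.$$

Every unmarked edge of these paths has an end of degree two, so every Hamiltonian cycle uses it. The cycle therefore uses exactly one $e_\sigma$ at each selector. If it obeys the constraints, it takes the detours $rwr'$ precisely for the pairs $(\sigma,w)$ with $\sigma$ selected. Thus constrained Hamiltonian cycles correspond exactly to configurations.

*Enforcing the constraints.* For each constrained pair $\{e,e'\}$, insert four consecutive vertices $b_1,\dots,b_4$ in $e$ and four consecutive vertices $c_1,\dots,c_4$ in $e'$. Join each $b_t$ to $c_t$ by a new path of length two, called a *rung*. An edge belonging to several pairs receives a separate block of four vertices for each. The resulting graph is $G^*$. It is simple because every $e_\sigma$ has been subdivided.

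A Hamiltonian cycle uses every rung. Along a subdivided edge it therefore uses alternate segments. Call the edge *on* if the cycle uses the odd-numbered segments, which include the first and last, and *off* otherwise.

If $e$ and $e'$ were both on, there would be a closed subcycle through $b_2,b_3,c_3,c_2$. If both were off, there would be one through $b_1,b_2,c_2,c_1$. So exactly one is on. If it is $e$, the cycle passes through the block along the zigzag
$$b_1,\ c_1,\ c_2,\ b_2,\ b_3,\ c_3,\ c_4,\ b_4,$$
where the midpoints of rungs are omitted from the notation.

Collapsing the zigzags gives a constrained Hamiltonian cycle of the multigraph, and this operation is reversible. Let $Z_\rho(\sigma)$ be the path through the register in state $\sigma$, including its detours and zigzags. This proves (1).

*The embedding.* Given $f$, draw the edges of each selector parallel to one another in a thin disc. Draw each detour as a thin finger from $rr'$ to $w$, so that $rwr'$ and $rr'$ together bound a disc. Choose the cores of the fingers first, with disjoint interiors that miss the graph. Then the interiors of the discs miss each other and the rest of the graph. Each constrained Hamiltonian cycle is now isotopic to its cycle $f(C)$.

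For each constrained pair, choose a thin band joining subarcs of its two edges, otherwise disjoint from the graph and from the other bands. Draw the four rungs in this band. A Hamiltonian cycle of $G^*$ meets the band in a single zigzag, which can be straightened within the band. This proves (2). ∎

### 7.2 Testing membership in $F$

Take $G$ from Section 6 and subdivide once every edge other than the $h_i$. We keep the names of its subgraphs. The graph $G'$ will be this subdivision together with some isolated vertices.

Put $n=4m+1$, and let $\mathbb F$ be a finite prime field with more than $n$ elements. Let $\chi$ be the multilinear polynomial over $\mathbb F$ in $m$ variables that equals $0$ on $F$ and $1$ on the rest of $\{0,1\}^m$. By interpolation, there are $\gamma_1,\dots,\gamma_n\in\mathbb F$ such that
$$q(0)=\sum_{j=1}^n\gamma_j\,q(j)\qquad\text{whenever }\deg q\le4m.$$

We use three kinds of register.

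- **Bit register $i$**, for $i\in[m]$. A state is a pair $(T_i,p_i)$. Here $T_i$ is an *unoriented* cycle that is bead $i$ of some $\mathcal N_\mu$, and $p_i\in\mathbb F[t]$ has degree at most $4$ and $p_i(0)\in\{0,1\}$. The state collects the interior vertices of route $1-p_i(0)$ of $T_i$. As an unoriented path, this route does not depend on the mode.
- **Check register $j$**, for $j\in[n]$. A state consists of a vector $y_j\in\mathbb F^m$ and elements $\eta_{jk}\in\mathbb F$, for $k\in[n]\setminus\{j\}$, satisfying
$$\sum_{k\ne j}\eta_{jk}=\gamma_j\,\chi(y_j).\tag{5}$$
It collects no vertex of the subdivision of $G$.
- **The mode register.** A state is a mode $\mu$. It collects all vertices of the subdivision of $G$ outside $\mathcal N_\mu$.

Assign bit register $i$ to $h_i$. Assign the check registers, and then the mode register, to $h_m$ after bit register $m$.

We impose the following consistency conditions:
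$$T_i=\text{bead }i\text{ of }\mathcal N_\mu,\qquad (y_j)_i=p_i(j),\qquad \eta_{jk}=-\eta_{kj}.\tag{6}$$
Each has the form $\pi(\sigma)=\pi'(\sigma')$, where $\sigma,\sigma'$ are the states of two registers and $\pi,\pi'$ take values in a finite set. To enforce it, add one isolated vertex for each element of that set. Among these vertices, let $\sigma$ collect only $\pi(\sigma)$, and let $\sigma'$ collect all except $\pi'(\sigma')$. Each is collected exactly once if and only if the condition holds.

Finally, give each register a private isolated vertex that all its states collect. This makes every collected set nonempty. We have now defined $G'$, and Lemma 6 gives $G^*$.

Consider a configuration, and put $S=\{i:p_i(0)=1\}$. The uncollected vertices are exactly those of $C_{\mu,S}$. Every edge other than the $h_i$ has an end of degree two, so the cycle of the configuration is $C_{\mu,S}$. Conversely, any states satisfying (6) form a configuration with this cycle.

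The polynomial $\chi(p_1(t),\dots,p_m(t))$ has degree at most $4m$. Hence, in every configuration,
$$\chi(S)=\sum_j\gamma_j\,\chi(y_j)=\sum_j\sum_{k\ne j}\eta_{jk}=0,$$
so $S\in F$. Proposition 5 and Lemma 6(2) therefore give the following.

**Proposition 7.** *If $\Sigma$ has an integer solution, then $G^*$ has an embedding in which every Hamiltonian cycle is unknotted.* ∎

### 7.3 Averaging over configurations

An antisymmetric array with zero diagonal and prescribed row sums exists whenever those sums total zero. Indeed, one can take all entries outside one row and its corresponding column to be zero.

Fix a mode $\mu$ and a set $S\in F$. Choose a random configuration over $(\mu,S)$ as follows. First choose the polynomials $p_i$ independently and uniformly, subject to $p_i(0)=s_i$. These determine the vectors $y_j$. Then choose $\eta$ uniformly among the antisymmetric arrays satisfying (5). Such arrays exist because the right sides of (5) total $\chi(S)=0$.

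**Lemma 8.** *Fix $\mu$. Let $I\subseteq[m]$ and $J\subseteq[n]$, with $|J|\le4$. The joint distribution of the states of the bit registers in $I$ and the check registers in $J$ depends on $S\in F$ only through $(s_i)_{i\in I}$.*

*Proof.* For a uniformly random polynomial of degree at most $4$ with given constant term, the values at up to four distinct nonzero points are independent and uniform. Apply this to each $p_i$ with $i\notin I$. It follows that the joint distribution of $(p_i)_{i\in I}$ and $(y_j)_{j\in J}$ depends only on $(s_i)_{i\in I}$.

Now condition on all the polynomials. Restrict $\eta$ to the entries with at least one index in $J$. This is an affine map into the space $\mathcal A$ of antisymmetric partial arrays satisfying (5) for $j\in J$.

The map is onto. Given a partial array in $\mathcal A$, the row sums still required on the nonempty set $[n]\setminus J$ total zero, so the array can be completed. The restriction of $\eta$ is therefore uniform on $\mathcal A$. Since $\mathcal A$ depends only on $(y_j)_{j\in J}$, the lemma follows. ∎

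**Proposition 9.** *If $G^*$ has an embedding in which every Hamiltonian cycle has $a_2=0$, then $\Sigma$ has a rational solution.*

*Proof.* Fix one diagram of this embedding, with its bilinear form $\omega$.

*Step 1: each mode gives a solution of $B$.* Fix $\mu$. Write the Hamiltonian cycle of a configuration in this mode as
$$Q_1\cdots Q_m\,Q_{m+1}\cdots Q_{m+n}\,Q_{m+n+1}.$$
For $i<m$, the path $Q_i$ runs from the entry of bead $i$ to the entry of bead $i+1$. The path $Q_m$ runs from the entry of bead $m$ to the end of bit register $m$. The path $Q_{m+j}$ is the path of check register $j$, and $Q_{m+n+1}$ is the remainder.

Thus $Q_i$ depends only on $p_i$ for $i\le m$, and $Q_{m+j}$ depends only on the state of check register $j$. The last path is constant.

For $S\in F$, take the expectation of (1) over the random configuration above. The left side is zero. For $i\le m$, let $\bar Q_i^s$ be the rational 1-chain obtained by averaging $Q_i$ over polynomials with $p_i(0)=s$. By independence, a term with indices $i<j<k<l\le m$ has expectation
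$$\omega(\bar Q_i^{s_i},\bar Q_k^{s_k})\,\omega(\bar Q_l^{s_l},\bar Q_j^{s_j}).$$

Every other term involves at most three bit registers and at most four check registers. By Lemma 8, its expectation is the restriction to $F$ of a function of at most three coordinates of $S$.

We have obtained a function of the form (2) that vanishes on $F$. By Lemma 3, the chains $\Lambda_i=\bar Q_i^1-\bar Q_i^0$ give a rational solution $x(\mu)$ of $B$.

*Step 2: for some mode, $x_\alpha x_\beta\neq0$.* Let $Z_i(T,p)$ be the path of bit register $i$ in state $(T,p)$, and put
$$A_i(T)=\mathbb E[Z_i(T,p)\mid p(0)=1]-\mathbb E[Z_i(T,p)\mid p(0)=0].$$
The fixed connector edges cancel in $\Lambda_i$, so
$$\Lambda_i=L_i+A_i(T_i).$$
The chain $A_i(T_i)$ depends only on the unoriented bead $T_i$. In contrast, $L_i$ changes sign when the mode reverses the orientation of that bead.

The graph $G^*$ contains the subdivision of $X$. By (Q4), $X$ has disjoint oriented triangles $T,T'$ with $\operatorname{lk}(T,T')\ne0$. Put $A=A_{\alpha^-}(T)$ and $A'=A_{\alpha^+}(T')$. For signs $\varepsilon,\varepsilon'$, any mode whose pair in $X$ is $(\varepsilon T,\varepsilon'T')$ has
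$$x_\alpha=\omega(\varepsilon T+A,\ \varepsilon'T'+A').$$
By bilinearity,
$$\sum_{\varepsilon,\varepsilon'=\pm1}\varepsilon\varepsilon'\,\omega(\varepsilon T+A,\ \varepsilon'T'+A')=4\operatorname{lk}(T,T')\ne0.$$
So some choice of oriented pair in $X$ gives $x_\alpha\ne0$, whatever pair is chosen in $Y$. The same argument gives a pair in $Y$ for which $x_\beta\ne0$, whatever pair is chosen in $X$.

Take the mode formed by these two pairs. Divide the left values of its solution by $x_\alpha$ and the right values by $x_\beta$. Lemma 2 gives a rational solution of $\Sigma$. ∎

**Proof of Theorem C.** Let $P^h(z_0,z_1,\dots,z_r)$ be the homogenization of $P(z_1,\dots,z_r)$. Take $\Sigma$ to be the system
$$P^h(z_0,\dots,z_r)=0,\qquad z_0=1+t_1^2+t_2^2+t_3^2+t_4^2.$$

If $P$ has a rational zero, clear denominators with a positive integer $z_0$. By Lagrange's four-square theorem, $\Sigma$ has an integer solution. Proposition 7 then gives an embedding of $G^*$ with no knotted Hamiltonian cycle.

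Conversely, such an embedding gives a rational solution of $\Sigma$ by Proposition 9. In this solution $z_0\ne0$, so $(z_1/z_0,\dots,z_r/z_0)$ is a rational zero of $P$. ∎
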